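\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{uw}[tw]{Remark}
\newtheorem{df}[tw]{Definition}
\newtheorem{cl}{Claim}
\newcommand{\supp}{{\rm supp\:}}
\newcommand{\cat}{{}^\frown}
\newcommand{\cd}{{\cal D}}
\newcommand{\cg}{{\cal G}}
\newcommand{\pf}[1]{\noindent{\it #1.} }
\newcommand{\kon}{\hfill$\square$\par\vspace{0.3cm}}
\begin{document}

\begin{center}{\Large\bf A block homogeneous space containing no $c_0$ or $\ell_p$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.7cm}

\noindent{\small{\bf Summary}: We construct a reflexive Banach space with a subsymmetric basis which contains no $c_0$ or $\ell_p$ and is isomorphic to each of its block subspaces, and even to each subspace spanned by an infinite sequence of disjointly supported vectors. This solves the block homogeneous space problem in the negative.}
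\vspace{0.3cm}

\section{\large Introduction}

By the dichotomy of W.T.~Gowers \cite{g1} and the theorem of R.~Komorowski and N.~Tomczak-Jaegermann \cite{kt}, a Banach space isomorphic to all its closed infinite dimensional subspaces is isomorphic to $\ell_2$. If only block subspaces are taken into account, then $c_0$ and all the spaces $\ell_p$ are homogeneous as well. They are the only examples as long as the isomorphisms have to respect the bases:

\begin{tw}{\rm\cite{z,bclt}} A normalized basis which is equivalent to all its normalized block sequences is equivalent to the unit vector basis of $c_0$ or of some $\ell_p$, $1\le p<\infty$. The same holds for a normalized unconditional basis which is permutatively equivalent to all its normalized block sequences.
\end{tw}

A space with a basis is called {\it block homogeneous} if it is isomorphic to all its block subspaces. The block homogeneous space problem asks whether such a space must be isomorphic to $c_0$ or $\ell_p$. It is stated by V.~Ferenczi in \cite[Question 2.9]{f1} and, together with its version for disjointly supported sequences, in \cite[Conjecture 1.3]{f2}. See also C.~Rosendal \cite{r}, where a positive answer is considered likely.

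A block homogeneous space is minimal, so the problem concerns the last class of Gowers' classification \cite{g2}. A.M.~Pelczar \cite{p} found a minimal subspace in every space saturated with subsymmetric sequences. Her proof gives a basis which is reproduced by a block sequence in each of its block subspaces (cf.\ \cite{fpr}), and an isomorphic version of her theorem is proved in \cite{f1}. Schlumprecht's space is even complementably minimal \cite{as}. These results place a copy of a space inside each of its block subspaces, but they do not identify the block subspaces themselves.

We show that both versions of the problem have a negative answer. There is a reflexive space $X$ with a subsymmetric basis, containing no $c_0$ or $\ell_p$, such that all subspaces spanned by infinite disjointly supported sequences are uniformly isomorphic to $X$ (Theorem \ref{main}). Its convexifications form a continuum of totally incomparable examples.

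The norm is defined implicitly, as in \cite{fj,s}, and we use $\ell_1$-averages and rapidly increasing sequences in the manner of \cite{s,gm}. The idea of imitating a prescribed basis by long flat vectors goes back to embeddings into spaces with symmetric bases, see \cite{d}. Implicit norms which plant prescribed finite structures in every subspace, and norms which add estimates over overlapping sets, appear in \cite{os,aost}. The last step is Pe\l czy\'nski's argument for the uniqueness of a universal space \cite{pe}; absorbing block subspaces occur also in \cite{fr}. The new feature is that the space has to imitate its own block sequences. For this purpose we allow a part of a vector to be rewritten as another vector during the computation of the norm. The main difficulty is to control repeated rewriting, and we do it by means of the non-planarity of the graph $K_{3,3}$.

\vspace{0.4cm}

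Let us fix the notation. The scalars are real. For $z\in c_{00}$ and a set $E$ of integers, $Ez$ is the restriction of $z$ to $E$. We write $E<E'$ if each element of $E$ is smaller than each element of $E'$, and $z<z'$ if $\supp z<\supp z'$; such sets or vectors are called successive. A basis is $1$-subsymmetric if it is $1$-unconditional and $1$-equivalent to its subsequences.

A {\it word} is a finite sequence of non-negative numbers, called its {\it letters}. We regard words as elements of $c_{00}$, and $w\cat w'$ is the concatenation of $w$ and $w'$. The order $\le$ is coordinatewise. We write $w\preceq w'$ if the sequence of non-zero letters of $w$ is coordinatewise dominated by a subsequence of $w'$. The coefficients of a functional $\phi$ are the numbers $\phi_t=\phi(e_t)$.

For standard facts on bases we refer to \cite{lt}. We will need the following principle, which goes back to B.~Mityagin \cite{m}.

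\begin{lem}\label{cb} If each of two $1$-unconditional bases is $c$-equivalent to a permutation of a subsequence of the other, then they span isomorphic spaces, with a constant depending only on $c$.
\end{lem}

Indeed, the Cantor--Bernstein bijection agrees with one of the two injections on a set of indices and with the inverse of the other on its complement, and both spaces split accordingly.

\section{\large The norm}

A {\it pattern} is a finite sequence of non-zero, disjointly supported words of a common length, with rational letters. Let $U_k=(u_{k,1},\dots,u_{k,d_k})$, $k\ge1$, be a list in which every pattern occurs infinitely often. Let $B_k$ be an integer bounding both the length of these words and $\sum_i\|u_{k,i}\|_1$. In particular $d_k\le B_k$.

For $k=1,2,\dots$ in turn we choose integers
$$m_k,\ n_k,\ N_k,\ m_{k,1},\ n_{k,1},\ m_{k,2},\ n_{k,2},\ \dots,\ m_{k,N_kd_k},\ n_{k,N_kd_k}.$$
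We require that $m_k\ge100\cdot2^kB_k$ and that in the resulting infinite list the successor of any term $q$ is at least $2^{2^q}$. This growth condition gives all the inequalities between parameters used below. Put
$$L_k=\sum_jn_{k,j},\qquad R_k=\prod_{i\le k}n_iL_i,\qquad S=8n_1^3,\qquad\theta=\frac1{27S^2}.$$
Notice that $R_k\le L_k^2$ and $L_k^{10}\le m_{k+1}$.

\begin{df}\rm A {\it gate of rank $k$} is a linear map, defined on words of a fixed length, of the form
$$\Gamma w=\frac1{N_k+|A|}\sum_{s\in A}\sum_{i=1}^{d_k}\Big(\frac1{m_{k,j(s,i)}}\sum_{t\in F_{s,i}}w_t\Big)u_{k,i},\qquad j(s,i)=(s-1)d_k+i.$$
Here $A\subset\{1,\dots,N_k\}$, and the (possibly empty) sets $F_{s,i}$ are successive in the order of $j(s,i)$ and satisfy $|F_{s,i}|\le n_{k,j(s,i)}$. We put $F_s=\bigcup_iF_{s,i}$.
\end{df}

For $t\in F_{s,i}$ we have
\begin{equation}\label{gate}
\|\Gamma e_t\|_1\le\frac{B_k}{N_km_{k,j(s,i)}}\le\frac1{N_k}.
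\end{equation}
The next two definitions refer to a norm $\|\cdot\|$ on $c_{00}$ for which the unit vectors form a normalized $1$-subsymmetric basis.

\begin{df}\rm A {\it step of rank $k$} is a linear map on words of a fixed length which replaces the part $w'$ of a word lying on a fixed interval by the word
$$\theta\big(f_1(\Gamma w'),\dots,f_q(\Gamma w')\big)$$
and keeps the other letters. Here $\Gamma$ is a gate of rank $k$, and $f_1<\dots<f_q$ are positive functionals of norm at most one. We say that the step (or its gate) {\it reads} the letters of $w'$ and {\it writes} the new ones.

A {\it program} is a finite, possibly empty, composition of steps, performed in the order of non-increasing ranks, in which no step reads a letter written by a step of the same rank. The letters of the initial word are called {\it original}.
\end{df}

\begin{df}\rm A {\it test of rank $k$} is a functional $\psi$ on words of one of the following two types. It has a {\it multiplicity} $P$.
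\begin{enumerate}
\item[(I)] $\psi(w)=m_k^{-1}\sum_{t\in F}(Tw)_t$, where $|F|\le n_k$ and $T$ is a program with ranks $\ge k$. Here $P=1$.
\item[(II)] $\psi(w)=h(\Gamma Tw)$, where $\Gamma$ is a gate of rank $k$, $T$ is a program with ranks $>k$, and $h$ is a positive functional of norm at most one. Here $P=n_k$, and we say that $\Gamma$ reads all of $Tw$.
\end{enumerate}
A {\it sample} of $z\in c_{00}$ is a word $(\|E_1z\|,\dots,\|E_qz\|)$, where $E_1<\dots<E_q$ are intervals. A {\it value of $\psi$ at $z$} is any number $\psi(w_1\cat\cdots\cat w_P)$, where $w_1,\dots,w_P$ are samples of $z$.
\end{df}

\begin{uw}\label{mon}\rm If $w\preceq w'$ and $T$ is a program defined on $w$, then $Tw\preceq T'w'$ for some program $T'$ using only ranks which occur in $T$. Indeed, proceeding rank by rank, omit the steps which read only zeros, and move the sets $F_{s,i}$ of the other steps along the embedding of the non-zero letters. In the same way, for a test $\psi$ there is a test $\psi'$ of the same type and rank with $\psi(w)\le\psi'(w')$. We will use this freely.
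\end{uw}

By (\ref{gate}) steps do not increase the $\ell_1$-norm. Moreover, a letter written by a step of rank $k$ depends on at most $L_k$ letters. This gives the following facts.
\begin{enumerate}
\item[(A)] The coefficients of a test of rank $k$ are at most $1/(Pm_k)$, and at most $1/N_k$ for type (II). A letter read by a step of rank $k'$ has coefficient at most $1/(PN_{k'})$.
\item[(B)] Write a test of rank at most $k$ as $\psi=\phi T$, where $T$ consists of its steps of rank $>k$. Then $\phi$ is a test of the same type and rank, with at most $R_k$ non-zero coefficients. It has the form
$$\phi(\zeta)=\sum_{t\in F}\phi_t\zeta_t+\sum_{\Gamma\in\cg}h_\Gamma(\Gamma\zeta),\qquad|F|+|\cg|\le n_k.$$
Here $\cg$ consists of the gates of rank $k$ which influence $\phi$, the letters in $F$ are not read by gates of rank $k$, and the coefficients of each $h_\Gamma$ lie in $[0,1]$.
\end{enumerate}

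We define $X$ as the completion of $c_{00}$ in a norm satisfying
\begin{align}
[z]&=\max\big\{\|z\|_\infty,\ \sup\{\mbox{values of tests at }z\}\big\},\label{n1}\\
\|z\|&=\sup\sum_{i\in\mathbb Z}2^{-|i|}[E_iz],\label{n2}
\end{align}
where the last supremum is taken over successive intervals $E_i$, almost all of them empty. To obtain such a norm, start from $\|\cdot\|_\infty$ and apply the two formulas repeatedly. We get an increasing sequence of $1$-subsymmetric norms, bounded by $\|\cdot\|_1$ in view of (A). It converges uniformly on bounded subsets of each $\mathbb R^n$. A value of a test involves only finitely many vectors and functionals, so the limit satisfies (\ref{n1}) and (\ref{n2}). From now on all notions refer to this norm. Clearly $[\,\cdot\,]$ is a $1$-subsymmetric norm too, and for successive intervals $E_t$
\begin{equation}\label{low}
\frac1{m_k}\sum_{t=1}^{n_k}\|E_tz\|\le[z]\le\|z\|\le3[z].
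\end{equation}

Let us indicate the role of the ingredients. Steps allow a long vector to act as a combination of the words of a pattern, and the weights $2^{-|i|}$ make room for this at the ends of intervals (Claim \ref{lower}). The term $|A|$ in a gate prevents the long vector from doing more than that combination (Claim \ref{upper}). The multiplicity in (II) produces, in every block subspace, vectors on which all gates of high rank are small (Section 4).

\begin{lem}\label{sample} If $w$ is a sample of $z$, then $\|w\|\le3\|z\|$.
\end{lem}

\pf{Proof} By (\ref{low}) it suffices to show that $\|w\|\le\|z\|$ for words $w=([E_1z],\dots,[E_qz])$. Let $\rho\in[0,1]$ be the least constant such that $[w]\le[z]+\rho\|w\|_1$ for all such pairs. By (\ref{n2}) also $\|w\|\le\|z\|+\rho\|w\|_1$. Apply this to restrictions of $w$ to intervals. By (A), every value of a test at $w$ is at most $[z]+\rho\|w\|_1/m_1$. Since $\|w\|_\infty\le[z]$, we get $\rho\le\rho/m_1$, that is $\rho=0$.\kon

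\section{\large The ``planarity'' Lemma}

Let $\nu$ be a step of a program, with gate $\Gamma_\nu$. Put $G_\nu(w)=\|\Gamma_\nu w'\|$, where $w'$ is the word read by $\nu$ when the program is applied to $w$. The function $G_\nu$ is monotone and subadditive. By (II), $G_\nu(w)\le\|z\|$ whenever $w$ is a sample of $z$. A word is a sample of itself, so $G_\nu(w)\le\|w\|$. By Lemma \ref{sample} the word written by $\nu$ has norm at most $3\theta G_\nu(w)$. Finally, by (\ref{gate}),
\begin{equation}\label{rank}
\sum_{\nu\ {\rm of\ rank}\ k}G_\nu(w)\le\|w\|_1/N_k.
\end{equation}

A {\it path} is a sequence of letters $t_0,\dots,t_q$, $q\ge0$, in which $t_0$ is original and each further letter is written by the step which reads the preceding one. Its {\it weight} is $w_{t_0}$ times the product of the corresponding matrix entries of the steps. Thus each letter equals the total weight of the paths ending in it. A path {\it passes through} $\nu$ if it contains a letter written by $\nu$.

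The following estimate does not depend on the length of the program.

\begin{lem}\label{planar} For every program and every word $w$ in its domain
$$\Psi(w):=\Big(\sum_\nu G_\nu(w)^2\Big)^{1/2}\le S\|w\|.$$
\end{lem}

\pf{Proof} We use induction on the number of steps. The first step turns $w$ into a word of norm at most $(1+3\theta)\|w\|$, so the inductive hypothesis gives the weaker bound $\Psi(w)\le3S\|w\|$ for all $w$. Fix $w$ with $\|w\|=1$.

Let $w^1,w^2,w^3$ be the restrictions of $w$ to three successive intervals, and put $g_\nu=\min_iG_\nu(w^i)$. We show first that
\begin{equation}\label{three}
g:=\Big(\sum_\nu g_\nu^2\Big)^{1/2}\le2.
\end{equation}
Assume that $g>0$ and put $\lambda_\nu=g_\nu/g$. Choose positive functionals $h_{\nu,i}$ of norm at most one such that $h_{\nu,i}\Gamma_\nu$ takes the value $g_\nu$ when the program is applied to $w^i$. Consider a path which starts in $w^i$ and ends in a letter $t$ read by $\nu$. Define its mass as its weight multiplied by $\lambda_\nu h_{\nu,i}(\Gamma_\nu e_t)$. For fixed $i$ and $\nu$ these paths have total mass $\lambda_\nu g_\nu$. For fixed $i$, the paths passing through a step $\nu'$ have total mass at most $3\theta SG_{\nu'}(w)$. This follows from the Cauchy--Schwarz inequality and the inductive hypothesis, applied to the steps following $\nu'$ and to the word written by $\nu'$.

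A {\it tripod} consists of a step $\nu$ with $g_\nu>0$ and three paths, starting in $w^1,w^2,w^3$ respectively and ending in letters read by $\nu$. Its mass is the product of the three masses divided by $(\lambda_\nu g_\nu)^2$. Its steps are $\nu$ and the steps through which its paths pass. The total mass of all tripods is $\sum\lambda_\nu g_\nu=g$. The mass of those containing a given step $\nu$ is at most $\lambda_\nu g_\nu+9\theta SG_\nu(w)$.

Any two tripods have a common step. To see this, draw the original letters on a horizontal line, each letter as a strand going upwards, and each step as a vertex which joins the consecutive strands it reads and emits the strands it writes. Contract the three intervals to points $o_1,o_2,o_3$ and join them to a point $o$ below the line. The resulting graph is planar. The steps of a tripod form a connected set adjacent to each $o_i$. Two disjoint sets of this kind, together with $o$, would give a $K_{3,3}$ minor, which is impossible.

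It follows that $g^2\le\sum_\nu(\lambda_\nu g_\nu+9\theta SG_\nu(w))^2$. Since $g_\nu\le1$ and $\Psi(w)\le3S$, we obtain $g\le1+27\theta S^2=2$, which is (\ref{three}).

Now cut off from $w$, one after another, shortest initial intervals on which the norm exceeds $m_1/n_1$. By (\ref{low}) there are fewer than $n_1$ of them. Separating their last letters, we split $w$ into successive pieces $w^l$: at most $n_1$ pieces of norm at most $m_1/n_1$, and at most $n_1$ single letters. For the former $\Psi(w^l)\le3Sm_1/n_1$. For the latter $\Psi(w^l)\le2/N_1$ by (\ref{rank}).

For each $\nu$ we have $G_\nu(w)\le\sum_lG_\nu(w^l)$. Every term of this sum, apart from the two largest ones, is the minimum of the triple which it forms with these two. Hence by (\ref{three})
$$\Psi(w)\le2\Big(\sum_l\Psi(w^l)^2\Big)^{1/2}+2\binom{2n_1}3\le\frac S2+4n_1^3=S.$$
\kon

The next lemma separates the images of two successive words.

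\begin{lem}\label{cut} Let $\psi=\phi T$ be a test, where $T$ is an initial part of its program. Let $w'<w''$ be words in its domain and put $c=\sum_{\nu\in T}G_\nu(w')G_\nu(w'')$. Then there are intervals $D'<D''$ such that
$$\phi(D'Tw')+\phi(D''Tw'')\ge\psi(w'+w'')-2\sqrt c-\max_t\phi_t(Tw')_t.$$
\end{lem}

\pf{Proof} For a path of $T$ ending in a letter $t$ of the final word, define its mass as its weight times $\phi_t$. The total mass of the paths from $w'$ through $\nu$ is obtained by applying the remaining part of $\psi$, which is a test, to the word written by $\nu$. So it is at most $3\theta G_\nu(w')\le G_\nu(w')$, and similarly for $w''$. For $q\ge0$ put
$$\sigma'(q)=\sum_{t>q}\phi_t(Tw')_t,\qquad\sigma''(q)=\sum_{t\le q}\phi_t(Tw'')_t.$$
Two paths keep their order unless they pass through a common step. Hence $\sigma'(q)\sigma''(q)\le c$. Take the least $q$ with $\sigma'(q)\le\sqrt c$. If $q\ge1$, then $\sigma''(q-1)\le\sqrt c$. Thus $D'=\{t:t<q\}$ and $D''=\{t:t\ge q\}$ are as required.\kon

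\section{\large Flat vectors}

For $z\in c_{00}$ let $\alpha_K(z)$ be the supremum of $\psi(w)$ over all tests $\psi$ of type (II) and rank $>K$ and all single samples $w$ of $z$. This is a seminorm, monotone on the positive cone. If a program is applied to a concatenation of $P$ samples of $z$, then each letter written by a step of rank $>K$ is at most $P\alpha_K(z)$.

\begin{lem}\label{invis} Let $k\ge2$. Every normalized block sequence in $X$ has a subsequence $\{y_l\}$ such that
$$\alpha_{k-1}\Big(\sum_{l\in I}y_l\Big)\le\frac{7|I|}{m_k^2}\qquad\mbox{for all finite $I$ with }|I|\ge m_k^{15}.$$
\end{lem}

The idea is that a test acts on a typical family of $m_k^2$ of the vectors $y_l$ no better than on $m_k^2$ samples of one vector.

\vspace{0.2cm}

\pf{Proof} Let $\cd_K^p(y)$ be the set of words $\zeta$ such that $\zeta\preceq T(w_1\cat\cdots\cat w_p)$ for some samples $w_1,\dots,w_p$ of $y$ and some program $T$ with ranks $>K$. The concatenation of words from $\cd_K^p(y)$ and $\cd_K^{p'}(y)$ belongs to $\cd_K^{p+p'}(y)$. A program with ranks in $(K',K]$ maps words from $\cd_K^p(y)$ into $\cd_{K'}^p(y)$.

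If $\|y\|=1$, then the words of length $R_K$ in $\cd_K^1(y)$ form a subset of $[0,1]^{R_K}$. The non-empty subsets of this cube are totally bounded in the Hausdorff distance. So we can choose inductively a subsequence $\{y_l\}$ and integers $k=K_1<K_2<\dots$ such that
\begin{enumerate}
\item[(a)] for $l\le l'$, each word of length $R_{K_l}$ in $\cd^1_{K_l}(y_l)$ is within $\ell_1$-distance $2^{-l}$ of a word in $\cd^1_{K_l}(y_{l'})$;
\item[(b)] $\|y_l\|_1\le2^{-l}m_{K_{l+1}}$.
\end{enumerate}

Put $r=m_k^2$. Let $\psi$ be a test of type (II) and rank $k'\ge k$, applied to a sample of $\sum_{l\in I}y_l$. The letters whose intervals meet the supports of two or more vectors $y_l$ have sum at most $2|I|$. By (A) they contribute at most $|I|/r$. The rest of the sample is a sum of successive words $w_l$, $l\in I$, where $w_l$ is, up to zeros, a sample of $y_l$. In particular $\psi(w_l)\le1$ and $\|w_l\|\le3$.

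Let $I'=\{l\in I:K_l\ge k'\}$ and $n=|I'|$. All but at most one of the other indices satisfy $K_{l+1}<k'$, so by (b) and (A) these indices contribute at most $2\le|I|/r$. It remains to show that $\sum_{l\in I'}\psi(w_l)\le5|I|/r$. This is trivial if $n\le m_k^{13}$, so assume that $n>m_k^{13}$.

For $l<l'$ in $I'$ let $c(l,l')$ be the sum of $G_\nu(w_l)G_\nu(w_{l'})$ over the steps of rank $>K_l$. By (b), (\ref{rank}) and Lemma \ref{planar},
$$c(l,l')\le2^{-l}+3S\Big(\sum_{K_l<{\rm rank}\,\nu\le K_{l+1}}G_\nu(w_{l'})^2\Big)^{1/2}.$$
These ranges of ranks are disjoint for different $l$. Using Lemma \ref{planar} again, we get for every $l'$
\begin{equation}\label{inter}
\sum_{l<l'}c(l,l')\le1+9S^2\sqrt n\le10S^2\sqrt n.
\end{equation}
We claim that for every set $H=\{l_1<\dots<l_r\}\subset I'$
\begin{equation}\label{proj}
\sum_{l\in H}\psi(w_l)\le3+2\Big(r\sum_{l,l'\in H,\ l<l'}c(l,l')\Big)^{1/2}.
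\end{equation}
Granting this, average (\ref{proj}) over all such sets $H$. By concavity of the square root and (\ref{inter}),
$$\frac rn\sum_{l\in I'}\psi(w_l)\le3+2\Big(\frac{10S^2r^3}{\sqrt n}\Big)^{1/2}\le5,$$
since $10S^2\le m_k^{1/2}$. This is the required estimate.

To prove (\ref{proj}) put $y=y_{l_r}$, $W_j=\sum_{i\ge j}w_{l_i}$ and $c_j=\sum_{i>j}c(l_j,l_i)$. Write $\psi=\phi_jT_j$, where $T_j$ consists of the steps of rank $>K_{l_j}$. For $j=r,\dots,1$ we construct words $\zeta_j\le T_jW_j$ belonging to $\cd^{r-j+1}_{K_{l_j}}(y)$ such that the numbers $\Delta_j=\psi(W_j)-\phi_j(\zeta_j)$, with $\Delta_{r+1}=0$, satisfy
\begin{equation}\label{defect}
\Delta_j\le\Delta_{j+1}+2\sqrt{c_j}+1/N_k+2^{-l_j}.
\end{equation}

Apply Lemma \ref{cut} to $T_j$ and $w_{l_j}<W_{j+1}$, obtaining $D'<D''$. The maximum appearing there is at most $1/N_k$. If $j=r$, put $\zeta''=0$. Otherwise write $T_j=T'T_{j+1}$ and put $\zeta''=D''T'\zeta_{j+1}$. Then $\zeta''\in\cd^{r-j}_{K_{l_j}}(y)$ and, by positivity,
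$$\phi_j(\zeta'')\ge\phi_j(D''T_jW_{j+1})-\Delta_{j+1}.$$
The restriction of $T_jw_{l_j}$ to $D'\cap\supp\phi_j$ belongs to $\cd^1_{K_{l_j}}(y_{l_j})$, and by (B) it has at most $R_{K_{l_j}}$ non-zero letters. By (a) we can decrease its letters, by at most $2^{-l_j}$ in total, to obtain a word $\zeta'\in\cd^1_{K_{l_j}}(y)$. Since $\zeta'<\zeta''$, the word $\zeta_j=\zeta'+\zeta''$ has all the required properties.

The multiplicity of $\psi$ is $n_{k'}\ge r$, so $\phi_1(\zeta_1)\le[y]\le1$. Summing (\ref{defect}) we get $\psi(W_1)\le3+2\sum_j\sqrt{c_j}$, which implies (\ref{proj}).\kon

\begin{df}\rm A vector $\xi\in c_{00}$ is {\it $K$-flat} if $\|\xi\|=1$, $\alpha_K(\xi)\le1/R_K$, and $\sum_t\|E_t\xi\|\le4$ for any family of at most $R_K$ successive intervals $E_t$.
\end{df}

\begin{lem}\label{flat} For every $K\ge1$ and every normalized block sequence, a positive multiple of a finite sum of its terms is $K$-flat.
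\end{lem}

\pf{Proof} Put $k=K+1$, $m=m_k$, $R=R_K$, and take $\{y_l\}$ from Lemma \ref{invis}. Let $t_i=m^{15}R^i$ and $\beta_i=\sup_{|I|=t_i}\|\sum_{l\in I}y_l\|$ for $0\le i\le m$. Since $t_m\le n_k$, (\ref{low}) gives $\beta_m/t_m\ge1/m>2^{-m}\beta_0/t_0$. Hence for some $i<m$ there is a set $I$ with $|I|=Rt_i$ and $\|\sum_{l\in I}y_l\|>R\beta_i/2$. Let $\xi$ be this sum, normalized.

The vector $\xi$ is a sum of $R$ successive vectors of norm at most $2/R$. For $R$ successive intervals, there are fewer than $2R$ pairs consisting of an interval and one of these vectors whose support it meets. So $\sum_t\|E_t\xi\|\le4$. Finally $\|\sum_{l\in I}y_l\|\ge|I|/m$, hence $\alpha_K(\xi)\le7/m\le1/R$.\kon

\section{\large Block subspaces and homogeneity}

\begin{df}\rm A {\it pattern sequence} is a family $\{v_{n,i}\}$ of vectors of $X$ obtained by placing patterns $(v_{n,i})_i$, $n=1,2,\dots$, on successive intervals.
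\end{df}

We can now state the main results.

\begin{tw}\label{main} The space $X$ is reflexive, has a $1$-subsymmetric basis, and contains no isomorphic copy of $c_0$ or $\ell_p$, $1\le p<\infty$. There is a constant $C$ such that every subspace of $X$ spanned by an infinite sequence of non-zero disjointly supported vectors is $C$-isomorphic to $X$. In particular $X$ is block homogeneous.
\end{tw}

\begin{wn} Every basic sequence in $X$ has a subsequence spanning a space isomorphic to $X$. In particular $X$ is minimal.
\end{wn}

\pf{Proof of Corollary} By reflexivity a normalized basic sequence is weakly null, so it has a subsequence equivalent to a block sequence.\kon

\pf{Proof of Theorem \ref{main}} We will embed the span of any pattern sequence, as a complemented subspace, into any block subspace. To this end we replace the patterns one at a time, and so we need estimates which hold between arbitrary words $b,b'$. We begin with the lower one.

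\begin{cl}\label{lower}\rm Let $z$ be a word, $w$ a sample of $z$, $\Gamma$ a gate of rank $k$, and $v=\Gamma w$. Then for all words $b,b'$
$$\|b\cat\tfrac\theta9v\cat b'\|\le\|b\cat z\cat b'\|+2^{-k}\|z\|.$$
\end{cl}

\pf{Proof of Claim \ref{lower}} Put $\varepsilon=2^{-k}\|z\|$. We have $\|v\|\le[z]$, and hence $\|v\|_1\le B_k\|z\|\le m_k\varepsilon$. We say that an interval meets $v$ if it meets the positions occupied by $v$.

1. For every word $b$
\begin{equation}\label{end}
\|b\cat\tfrac14v\|\le\|b\cat z\|,\qquad\|\tfrac14v\cat b\|\le\|z\cat b\|.
\end{equation}
Indeed, take a sum as in (\ref{n2}) for $b\cat\frac14v$, and let $E_{i_0}$ be the first interval meeting $v$. With $i_1=\max\{i_0+1,0\}$ we have $\sum_{i\ge i_0}2^{-|i|}\le4\cdot2^{-i_1}$. So the sum is at most $\sum_{i\le i_0}2^{-|i|}[E_ib]+2^{-i_1}[z]\le\|b\cat z\|$. The second inequality is symmetric.

2. Let $0<c\le\theta/3$ and $\sigma\ge0$. Suppose that $\|b_1\cat cv\cat b_1'\|\le\|b_1\cat z\cat b_1'\|+\sigma$ for all final segments $b_1$ of $b$ and all initial segments $b_1'$ of $b'$. We show that
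\begin{equation}\label{half}
[b\cat cv\cat b']\le[b\cat z\cat b']+(\sigma+\varepsilon)/2.
\end{equation}
For the supremum norm and for tests of rank $\ge k$ this follows from the bounds on $v$ and from (A). Let $\psi$ be a test of rank $<k$, applied to $P$ samples of $b\cat cv\cat b'$. We modify each sample separately.

If at most one of its intervals meets $v$, we use the assumption for the corresponding letter. This costs at most $\sigma/(2P)$.

Otherwise consider three parts of $v$: the one in the first interval meeting $v$, the one in the intermediate intervals, and the one in the last interval. By convexity we may keep only one part, multiplied by $3$, without decreasing the value of $\psi$. If it is the first or the last part, then by (\ref{end}) the new word is $\preceq$ a sample of $b\cat z\cat b'$.

If it is the middle part, then the intermediate letters are at most $\theta\|E_tv\|$. Replace by zeros those which are read by steps of rank $\ge k$. By (A) this costs at most $\varepsilon/(2P)$. If some intermediate letters are not read by such steps, consider the stretch from the first of them to the last. Any step of rank $\ge k$ touching this stretch acts inside it and reads only zeros, so we omit it. Now put the word $w$ in place of the stretch, and apply to it a new step with gate $\Gamma$, whose functionals norm the vectors $E_tv$. After all steps of rank $\ge k$ the new word is $\succeq$ the old one.

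In all cases we have passed to words which are $\preceq$ samples of $b\cat z\cat b'$. So (\ref{half}) follows from Remark \ref{mon}.

3. Let $c=\theta/9$, and let $\sigma\ge0$ be the least number such that $\|b\cat cv\cat b'\|\le\|b\cat z\cat b'\|+\sigma$ for all $b,b'$. It is finite. We check that each sum in (\ref{n2}) for $b\cat cv\cat b'$ is at most $\|b\cat z\cat b'\|+(\sigma+\varepsilon)/2$. This will give $\sigma\le\varepsilon$.

If at most one interval meets $v$, use (\ref{half}). Otherwise keep one of the three parts of $v$, multiplied by $3$, as before. For the first part use the inequality $[b_1\cat\frac\theta3v]\le[b_1\cat z]+\varepsilon/2$, which follows from (\ref{end}) and (\ref{half}). The last part is symmetric. The middle part contributes at most $12c\,2^{-|i|}[v]\le2^{-|i|}[z]$, where $i$ is an intermediate index of least modulus, and we can put $z$ in the place with this index.\kon

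For the next three Claims fix $k$ and a block subspace $Y$ spanned by positive vectors. We write $u_i,d,B,N,L$ for $u_{k,i},d_k,B_k,N_k,L_k$, and $m(j),n(j)$ for $m_{k,j},n_{k,j}$. By Lemma \ref{flat} choose integers $k<K_1<\dots<K_L$ and positive vectors $\xi_1<\dots<\xi_L$ in $Y$, as far out as we wish, such that $\xi_l$ is $K_l$-flat and $\|\xi_l\|_1\le m_{K_{l+1}}/L$ for $l<L$. Split $\{1,\dots,L\}$ into successive intervals $I_j$ with $|I_j|=n(j)$, and put
$$y_j=\frac{m(j)}{n(j)}\sum_{l\in I_j}\xi_l\quad(j\le Nd),\qquad x_i=\sum_{s=1}^Ny_{j(s,i)}\quad(i\le d).$$

\begin{cl}\label{ris}\rm Let $z=\sum_lc_l\xi_l$, where $0\le c_l\le c\le1$. Then $\|z\|_\infty$ and all values at $z$ of tests of rank $>k$ are at most $3c$. Moreover $\alpha_k(z)\le L^{-5}$.
\end{cl}

\pf{Proof of Claim \ref{ris}} Consider a test of rank $k'\le K_l$ at $\xi_l$, and write it as $\phi T$, where $T$ consists of the steps of rank $>K_l$. There are at most $R_{K_l}$ letters in $\supp\phi$. By flatness the original ones have sum at most $4P$, and the written ones have sum at most $P$. By (A) the value is at most $5/m_{k'}$. Together with $\alpha_{K_l}(\xi_l)\le1/R_{K_l}$ this gives $\alpha_k(\xi_l)\le5/m_{k+1}$, hence $\alpha_k(z)\le L^{-5}$.

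Now fix a test of rank $k'>k$. Its values at the vectors $\xi_l$ with $K_l\ge k'$ add up to at most $5L/m_{k+1}\le1$. Its values at those with $K_{l+1}<k'$ add up to at most $1$, by (A). At most one index $l$ is left, and it contributes at most $1$.\kon

\begin{cl}\label{exact}\rm For every $j$ we have $\|y_j\|\le10n_kB/N$. If $x=\sum_ia_ix_i$ with $0\le a_i\le1$, and $j=j(s,i)$, then for any family of at most $n(j)$ successive intervals $E_t$
\begin{equation}\label{slot}
\frac1{m(j)}\sum_t\|E_tx\|\le4a_i+\frac1N.
\end{equation}
The term $4a_i$ can be omitted if no $E_t$ meets $\supp y_j$.
\end{cl}

\pf{Proof of Claim \ref{exact}} Fix $j$ and write $y,m,n$ for $y_j,m(j),n(j)$. For an interval $E$ let $\mu(E)$ be the proportion of the vectors $\xi_l$, $l\in I_j$, which are supported in $E$. By flatness, for at most $R_k$ successive intervals $E_t\subset E$,
\begin{equation}\label{pieces}
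\sum_t\|E_ty\|\le4m\min\{1,\mu(E)+2/n\}.
\end{equation}
Suppose that $\delta\ge2m/n$ and
\begin{equation}\label{hyp1}
\|Ey\|\le\rho\mu(E)+\delta\qquad\mbox{for all intervals }E.
\end{equation}
This is true for $\rho=m$, $\delta=2m/n$. We improve the estimate by iteration.

Take a test of rank $\le k$ at $Ey$, and write it as $\phi T$ according to (B). The letters written by $T$ contribute at most $R_kPL^{-5}\le1/n$, by Claim \ref{ris}. Next consider the original letters which lie in a set $F_{s,i}$, with $j(s,i)\ge j$, of a gate from $\cg$. By (\ref{gate}) their coefficients are at most $B/(Nm)$. So by (\ref{pieces}) they contribute at most $4n_kB\mu(E)/N+1/n$. The number of the remaining letters in $\supp\phi$ is at most $n_k(1+\sum_{j'<j}n(j'))\le m$. By (A) and (\ref{hyp1}) they contribute at most $\rho\mu(E)/2+m\delta$. Using Claim \ref{ris} for the other terms in (\ref{n1}), we get
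$$[Ey]\le\Big(\frac\rho2+\frac{4n_kB}N\Big)\mu(E)+2m\delta.$$
By (\ref{n2}), (\ref{hyp1}) holds with $\rho/2+4n_kB/N$ and $6m\delta$ in place of $\rho$ and $\delta$. After $m$ iterations, since $n\ge2^{2^m}$, we arrive at
$$\|Ey_j\|\le\frac{9n_kB}N\mu(E)+\frac1{m(j)}.$$
This gives the first assertion.

Now take at most $n(j)$ successive intervals $E_t$. For $j'>j$ the last inequality, applied to $y_{j'}$, gives $\sum_t\|E_ty_{j'}\|\le1$. For $j'\le j$ this sum is at most $4m(j')$ by (\ref{pieces}). Since $Nd+4\sum_{j'<j}m(j')\le m(j)/N$, the remaining assertions follow.\kon

\begin{cl}\label{upper}\rm Let $0\le a_i\le1$, $x=\sum_ia_ix_i$ and $v=\sum_ia_iu_i$. Then for all words $b,b'$
$$\|b\cat x\cat b'\|\le\|b\cat12v\cat b'\|+2^{-k}.$$
\end{cl}

\pf{Proof of Claim \ref{upper}} Put $n=n_k$. Let $Z_s$ be the smallest interval containing the support of $\sum_iy_{j(s,i)}$, so that $Z_1<\dots<Z_N$. For an interval $E$ put now $\mu(E)=|\{s:Z_s\subset E\}|/N$, and regard $Ex$ as a word indexed by $E$. Suppose that $\delta\ge2n^2/N$ and that for all $E,b,b'$
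\begin{equation}\label{hyp2}
\|b\cat Ex\cat b'\|\le(1-\mu(E))\|b\cat b'\|+\mu(E)\|b\cat12v\cat b'\|+\rho\mu(E)+\delta.
\end{equation}
By Claim \ref{exact} we have $\|Z_sx\|\le n^2/N$, so this is true for $\rho=n^2$, $\delta=2n^2/N$. We will show that $(\rho,\delta)$ can be replaced by $(\rho/2,6n\delta)$. After $n$ iterations we have $\rho+\delta\le2^{-k}$, which proves the Claim.

The main point is the inequality
\begin{equation}\label{core}
[b\cat Ex\cat b']\le(1-\mu(E))[b\cat b']+\mu(E)[b\cat12v\cat b']+\frac\rho2\mu(E)+2n\delta.
\end{equation}
Assume it for a moment. Take a sum as in (\ref{n2}) for $b\cat Ex\cat b'$, with intervals $D_i$, and let $E_i\subset E$ be the part of $D_i$ lying in the middle word. Let $\Sigma\le\|b\cat b'\|$ be the same sum with $Ex$ replaced by zeros. For $E_i\ne\emptyset$ let $\Sigma_i\le\|b\cat12v\cat b'\|$ be obtained from $\Sigma$ by inserting $12v$ in the place of $E_i$. By (\ref{core}) our sum is at most
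$$\Big(1-\sum_i\mu(E_i)\Big)\Sigma+\sum_i\mu(E_i)\Sigma_i+\frac\rho2\mu(E)+6n\delta.$$
Since $\sum_i\mu(E_i)\le\mu(E)$, this gives (\ref{hyp2}) with the new constants.

We turn to (\ref{core}). By Claim \ref{ris}, the supremum norm and the tests of rank $>k$ give at most $[b\cat b']+\delta$. Let $\psi=\phi T$ be a test of rank $\le k$, with $F$, $\cg$, $h_\Gamma$ as in (B). Apply it to $w=w_1\cat\cdots\cat w_P$, where the $w_p$ are samples of $b\cat Ex\cat b'$.

For an original letter $t$ let $E_t\subset E$ be the part of its interval lying in the middle word. Let $w^0$ be the word obtained in place of $w$ when $Ex$ is replaced by zeros. The letter $t$ of $w-w^0$ lies between $0$ and $\|E_tx\|$. By Claim \ref{ris}, each written letter of $Tw$ exceeds the same letter of $Tw^0$ by at most $PL^{-5}\le\delta$.

\vspace{0.2cm}

{\it Letters in $F$.} Let $t\in F$ be an original letter, coming from $w_p$. By (\ref{hyp2}),
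$$(Tw)_t\le(1-\mu(E_t))(Tw^0)_t+\mu(E_t)w^*_t+\rho\mu(E_t)+\delta,$$
where $w^*_t$ is the value which this letter takes if $E_tx$ is replaced by $12v$. Put $\lambda_{t,p}=\mu(E_t)$, and $\lambda_{t,p'}=0$ for $p'\ne p$.

\vspace{0.2cm}

{\it Gates in $\cg$.} Let $\Gamma\in\cg$ have index set $A$, and let $p\le P$. Let $E_{\Gamma,p}$ be the smallest interval containing the sets $E_t$ for all letters $t$ of $w_p$ read by $\Gamma$. Call $s\in A$ a {\it $p$-hit} if $F_s$ contains a letter $t$ of $w_p$ with $E_t\cap Z_s\ne\emptyset$. Let $A_{\Gamma,p}$ be the set of all $p$-hits except the first and the last one, and put
$$\lambda_{\Gamma,p}=\frac{|A_{\Gamma,p}|}{N+|A|}.$$

If $s\in A_{\Gamma,p}$, then $Z_s\subset E_{\Gamma,p}$. Moreover, $F_s$ lies strictly between two letters of $w_p$ which are not read by $T$ and whose intervals meet the middle word. Since steps act on intervals, it follows that $Tw^0$ vanishes on $F_s$, and that $s$ is not a $p'$-hit for $p'\ne p$. Let $\Gamma'$ be the gate obtained by removing all the sets $A_{\Gamma,p}$ from $A$. Because of the denominator $N+|A|$ we have exactly
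$$\Gamma Tw^0=\Big(1-\sum_p\lambda_{\Gamma,p}\Big)\Gamma'Tw^0.$$
Apply (\ref{slot}) to every set $F_{s,i}$ and every sample. We obtain
$$\Gamma Tw\le\Big(1-\sum_p\lambda_{\Gamma,p}\Big)\Gamma'Tw^0+\sum_p\lambda_{\Gamma,p}\,4v+r_\Gamma,$$
where $r_\Gamma$ is a word with $\|r_\Gamma\|_1\le10PB/N\le\delta$. Indeed, the first and last hits contribute at most $8PB/N$ to this norm, the terms $1/N$ from (\ref{slot}) at most $PB/N$, and the letters written by $T$ at most $PB/N$.

\vspace{0.2cm}

{\it A random matching.} Consider the matrix $(\lambda_{\pi,p})$, where $p\le P$ and $\pi$ runs over the gates in $\cg$ and the original letters in $F$. Its row sums are at most $\mu(E)$, since for fixed $\Gamma$ the sets $A_{\Gamma,p}$ are disjoint. Its column sums are at most $\mu(E)$, since for fixed $p$ the intervals $E_{\Gamma,p}$ and $E_t$ involved are disjoint. By Birkhoff's theorem, a non-negative matrix with row and column sums at most one is a convex combination of matrices of partial matchings. So there is a random partial matching $M$ which contains each pair $(\pi,p)$ with probability $\lambda_{\pi,p}$ and is non-empty with probability at most $\mu(E)$.

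Define $V(M)$ by the formula for $\phi(Tw^0)$ in (B), with the following changes. A matched letter $t$ takes the value $w^*_t$, a matched gate gives $4v$, and an unmatched gate gives $\Gamma'Tw^0$. The above estimates, together with (A) and $|F|+|\cg|\le n$, yield
$$\psi(w)\le{\mathbb E}\,V(M)+\frac\rho2\mu(E)+2n\delta.$$
Clearly $V(\emptyset)\le[b\cat b']$. So (\ref{core}) will follow once we show that $V(M)\le[b\cat12v\cat b']$ for each matching $M$ which occurs.

If $\psi$ is of type (II) and rank $k$, and its final gate is matched, then $V(M)\le\|4v\|\le[12v]$. In all other cases we modify $w^0$ and $\psi$ as follows.
\begin{itemize}
\item If $p$ is matched with a letter $t$, give this letter the value $w^*_t$. It is not read by any step of rank $\ge k$.
\item If $p$ is matched with the gate $\Gamma$ of a step, then $\Gamma$ reads at least two letters of $w_p$ whose intervals meet the middle word. Just after the first of them insert the word $\theta(f_1(4v),\dots,f_q(4v))$, where $f_1,\dots,f_q$ are the functionals of this step, and omit the step. The inserted word is $\preceq$ a sample of $12v$, and no remaining step of rank $\ge k$ reads it.
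\item Replace each unmatched gate $\Gamma\in\cg$ by $\Gamma'$.
\end{itemize}
Each $p$ is matched at most once, so each of the $P$ parts of the new word is $\preceq$ a sample of $b\cat12v\cat b'$. After the steps of rank $\ge k$, all the letters used in $V(M)$ appear in their proper order. By Remark \ref{mon}, $V(M)\le[b\cat12v\cat b']$.\kon

\begin{cl}\label{univ}\rm Let $Z$ be the closed span of a pattern sequence $\{v_{n,i}\}$, and let $Y$ be a block subspace of $X$. There are operators $J:Z\to Y$ and $Q:X\to Z$ such that $QJ$ is the identity, $\|J\|\le13$ and $\|Q\|\le36/\theta$. Moreover $Jv_{n,i}<Jv_{n',i'}$ for $n<n'$.
\end{cl}

\pf{Proof of Claim \ref{univ}} Changing signs of coordinates, we may assume that $Y$ is spanned by positive vectors. Choose $k_1<k_2<\dots$ such that $U_{k_n}$ is the $n$-th pattern of our sequence and $2^{-k_n}\le2^{-n}\min_i\|v_{n,i}\|$. Carry out the above construction for each $k_n$, on successive intervals, obtaining vectors $x_{n,i}\in Y$. Put $Jv_{n,i}=x_{n,i}$. For finitely many non-zero $a_{n,i}\ge0$, Claim \ref{upper} applied to one $n$ after another gives
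$$\Big\|\sum a_{n,i}x_{n,i}\Big\|\le12\Big\|\sum a_{n,i}v_{n,i}\Big\|+\sum_n2^{-k_n}\max_ia_{n,i}\le13\Big\|\sum a_{n,i}v_{n,i}\Big\|.$$
Both families are disjointly supported, so $\|J\|\le13$.

Fix $n$ and use the notation of the construction for $k=k_n$. Let $\xi_l^*$ be a positive functional of norm one, supported in $\supp\xi_l$, with $\xi_l^*(\xi_l)=1$. Put
$$g_{n,i}=\frac1{2N}\sum_{s=1}^N\frac1{m(j(s,i))}\sum_{l\in I_{j(s,i)}}\xi_l^*.$$
Then $\supp g_{n,i}\subset\supp x_{n,i}$ and $g_{n,i}(x_{n,i})=1/2$. For positive $z\in c_{00}$ we have $\sum_ig_{n,i}(z)u_i\le\Gamma w$. Here $w$ is the sample of $z$ on the smallest intervals containing the supports of the $\xi_l$, and $\Gamma$ is the gate with $A=\{1,\dots,N\}$ and $F_{s,i}=I_{j(s,i)}$. Applying Claim \ref{lower} to one $n$ after another, we get
$$\frac\theta9\Big\|\sum_{n,i}g_{n,i}(z)v_{n,i}\Big\|\le\|z\|+\sum_n2^{-k_n}\|z\|\le2\|z\|.$$
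So the positive operator $Qz=2\sum g_{n,i}(z)v_{n,i}$ is as required.\kon

We can now finish the proof of the Theorem. All isomorphisms below have universal constants. Let $W$ be the closed span of the pattern sequence formed by $U_1,U_2,\dots$, and let $Y$ be spanned by non-zero disjointly supported vectors $z_1,z_2,\dots$. After a change of signs and a small perturbation, we may assume that these vectors are positive, finitely supported and have rational coordinates.

Choose $1=q_1<q_2<\dots$ so that each interval $[q_j,q_{j+1})$ contains some $\min\supp z_n$, and so that $\min\supp z_n<q_j$ implies $\max\supp z_n<q_{j+1}$. The vectors whose supports begin in $[q_j,q_{j+1})$ form a pattern placed on $[q_j,q_{j+2})$. Separating odd and even $j$, we split $\{z_n\}$ into two pattern sequences.

Thus the natural basis of $W\oplus Y$ consists of three pattern sequences. Every pattern occurs infinitely often among the $U_k$, so by subsymmetry they are $1$-equivalent to three disjoint subfamilies of the basis of $W$. Lemma \ref{cb} gives $W\oplus Y\simeq W$. In particular $W\oplus W\simeq W$. On the other hand, some subsequence of $\{z_n\}$ is a block sequence. Hence by Claim \ref{univ} we have $Y\simeq W\oplus Y_0$ for some space $Y_0$, and
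$$Y\simeq W\oplus Y_0\simeq W\oplus W\oplus Y_0\simeq W\oplus Y\simeq W.$$
This applies also to $Y=X$, so all the spaces $Y$ are uniformly isomorphic to $X$.

Suppose finally that $X$ contains $c_0$ or $\ell_p$. Then some block sequence is equivalent to the unit vector basis of this space. By Claim \ref{univ} it has a further block sequence equivalent to the basis of $X$. So the basis of $X$ is itself equivalent to that of $c_0$ or $\ell_p$. By (\ref{low}) only $\ell_1$ is possible. But by Claim \ref{exact}, for every $k$ some average of normalized successive vectors has norm at most $1/m_{k,1}$, which excludes $\ell_1$. By James' theorem $X$ is reflexive.\kon

For $1<p<\infty$ the Theorem holds also for the $p$-convexification $X^{(p)}$, normed by $\|\,|z|^p\|^{1/p}$. Indeed, given a positive block sequence in $X^{(p)}$, apply Claim \ref{univ} to the span of the $p$-th powers of its terms. Replace $v_{n,i}$ and $x=x_{n,i}$ by their $p$-th roots, and replace $2g=2g_{n,i}$ by the functional $g'(z)=2\sum_tg_tx_t^{1-1/p}z_t$. Then $g'(x^{1/p})=1$, and $|g'(z)|^p\le2g(|z|^p)$ by Jensen's inequality. So Claim \ref{univ} holds in $X^{(p)}$ for $p$-th roots of pattern sequences, and the decomposition argument applies without change.

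The norm of a sum of $n_k$ normalized successive vectors in $X^{(p)}$ lies between $(n_k/m_k)^{1/p}$ and $n_k^{1/p}$. This excludes $c_0$ and $\ell_q$ for $q\ne p$, while a block copy of $\ell_p$ would give a copy of $\ell_1$ in $X$. The same bounds show that the spaces $X^{(p)}$, $1\le p<\infty$, are pairwise totally incomparable.

\end{document}
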